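\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\nm}[1]{\left\Vert #1\right\Vert}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Hyperbolic NLS on the Null Cylinder]
{Global Regularity and Norm Growth for a Hyperbolic
Schr\"odinger Equation on the Null Cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic hyperbolic Schr\"odinger equation
$i\partial_t u+\partial_x\partial_y u=|u|^2u$ on $\R\times\T$. The periodic
direction is null, so the $L^4$ Strichartz estimate loses a quarter of a
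derivative, and the energy has no sign. We prove that the equation is
nevertheless globally and unconditionally well-posed in $H^s$, for every
$s>\frac12$, whenever the $L^2$ norm of the data is at most $\frac1{50}$. The
exponent $\frac12$ cannot be lowered. We also prove that \emph{every} nonzero
solution in this class has $H^s$ norm growing at least like $|t|^s$. For
localized data we obtain modified scattering and asymptotic completeness, and
we show that this growth rate is exact when $s\le1$. The mechanism is a
pointwise majorant in phase space, which is unaffected by the interaction
responsible for the loss of derivatives.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global Cauchy theory for the cubic hyperbolic
Schr\"odinger equation
\begin{equation}\label{eq:nls}
i\partial_t u+\partial_x\partial_y u=|u|^2u .
\end{equation}
Here $t,x\in\R$ and $y\in\T=\R/2\pi\Z$. The sign of the nonlinearity is
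immaterial, since it is reversed by $u\mapsto\bar u(t,-x,y)$. In the plane, a
linear change of variables turns $\partial_x\partial_y$ into
$\partial_1^2-\partial_2^2$, and \eqref{eq:nls} becomes the envelope equation
for gravity waves on deep water; see \cite{GS1993,SW2024} for background. The
equation conserves the mass $\int|u|^2$ and the energy
$\int\operatorname{Re}(\partial_xu\,\partial_y\bar u)+\frac12|u|^4$. The energy
is indefinite, so it does not control any derivative. The mass is critical for
the scaling $u\mapsto\mu^{1/2}u(\mu t,\mu x,y)$, which preserves the cylinder.

What is known on a flat two-dimensional domain depends on whether its null
lines close up. When they do not, one may hope for an $L^4$ Strichartz estimate
with little or no loss, and then for global solutions of small mass. This is
classical in the plane. It was proven by Deng, Fan and Zhao \cite{DFZ2025} for
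$\partial_1^2-\partial_2^2$ on $\R\times\T$, and by Liang, Shen and Wang
\cite{LSW2026} on certain irrational tori, using the method of Herr and Kwak
\cite{HK2024}.

Closed null lines change the picture. On the square torus the Strichartz
estimate loses a quarter of a derivative, and the equation is locally
well-posed for $s>\frac12$ \cite{W2013} and ill-posed for $0<s\le\frac12$
\cite{ShW2026}. The same loss occurs for the operator in \eqref{eq:nls}
\cite{BSTW2024,BSTW2025}. Thus half a derivative separates the local theory
from the only useful conservation law. To our knowledge, global well-posedness
has not been established in either geometry, even for small smooth data. We
settle this problem for the cylinder, for all data of small mass in $H^s$,
$s>\frac12$, and we describe the solutions for large times.

The proofs rest on the following observation. A Fourier transform in $y$ turns
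$i\partial_t+\partial_x\partial_y$ into a free transport operator, with the
$n$th mode moving at speed $n$. This is the Wigner correspondence, which was
applied in the opposite direction to Boltzmann's equation in
\cite{CDP2019a,CDP2019b}. The loss of derivatives comes entirely from the
interaction of a mode with itself. That interaction is a pointwise rotation of
phase, so it disappears on taking absolute values. All the other interactions
are transversal. We show that they can be summed over all modes and integrated
over all times without any loss, both in $L^2$ and in $L^\infty$, at the price
of two factors of the $L^2$ norm. It follows that the solution lies below a
fixed bounded function on phase space. Regularity is then propagated by linear
estimates.

Majorants along characteristics go back to Tartar's work on quadratic systems
with finitely many speeds \cite{T1981} (see also \cite{BS2020}), and to the
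comparison arguments of \cite{KS1978,IS1984} for Boltzmann's equation. The
removal of real potentials by passing to the modulus is familiar from the
Thirring model \cite{D1978,C2011}. The difficulty here is that there are
infinitely many speeds, and that smallness is available only in the critical
norm.

The phase rotation does have a lasting effect, because it never decays. We use
it to show that all nonzero solutions of small mass transfer energy to high
frequencies at a polynomial rate. For comparison, Hani, Pausader, Tzvetkov and
Visciglia \cite{HPTV2015} constructed particular small solutions of the
elliptic equation on $\R\times\T^d$, $2\le d\le4$, with unbounded Sobolev
norms.

\textbf{Organization of the paper.}
Section \ref{sec:main} fixes notation and states the results. Section
\ref{sec:prop} contains the key trilinear estimate and two consequences of it.
Global solutions are constructed in Section \ref{sec:glob}; their regularity
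and their dependence on the data are studied in Sections \ref{sec:pers} and
\ref{sec:cont}. Sections \ref{sec:growth} and \ref{sec:scat} treat the growth
of Sobolev norms and asymptotic completeness. The estimate needed for
unconditional uniqueness is proven in Appendix \ref{app:A}, and the trilinear
estimate in Appendix \ref{app:B}.

\section{Notation and Main Results}\label{sec:main}

\subsection{Notation}

We give $\T$ the measure $dy/2\pi$ and write $u=\sum_nu_n(t,x)e^{iny}$. The
phase space is $\Omega=\Z\times\R$, with points $w=(n,z)$. The norm of
$L^p(\Omega)$ is denoted by $\nm{\cdot}_p$, and we set
$X=L^2(\Omega)\cap L^\infty(\Omega)$, with the sum of the two norms. The
\emph{profile} of $u$ is
\begin{equation}
f(t,n,z)=u_n(t,z+nt).
\end{equation}
We have $\nm{f(t)}_2=\nm{u(t)}_{L^2}$ and, for $s\geq0$,
\begin{equation}
\nm{u(t)}_{H^s}\simeq\nm{f(t)}_{\cH^s}
:=\nm{\jb n^sf(t)}_2+\nm{\jb{\partial_z}^sf(t)}_2 .
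\end{equation}
The one-dimensional Sobolev embedding gives $\cH^s\subset X$ for $s>\frac12$.
We write $f_0=f(0)$, and $f^*_J(w)=\sup_{t\in J}|f(t,w)|$ for an interval $J$.

Let $v_t=(1,-t)$, and define
\begin{equation}
Q(f_1,f_2,f_3)(t,w)=\sum_{(a,b)\in\Z^2\setminus\{0\}}
f_1(t,w+av_t)\,\overline{f_2(t,w+(a+b)v_t)}\,f_3(t,w+bv_t).
\end{equation}
We abbreviate $Q(f)=Q(f,f,f)$. Suppose that
$u\in L^\infty_{\rm loc}H^s$ with $s>\frac12$. Then $u\in L^\infty_{\rm loc}L^4$
and $\sum_n|u_n(t,x)|<\infty$ almost everywhere. Expanding $|u|^2u$, we see
that $u$ solves \eqref{eq:nls} in the sense of distributions if and only if
its profile solves
\begin{equation}\label{eq:prof}
i\partial_tf=|f|^2f+Q(f).
\end{equation}
By a \emph{profile solution} on an interval $I$ we mean a measurable function
$f$ with two properties. First, $f^*_J\in L^2(\Omega)$ for every compact
$J\subset I$. Second, for almost every $w$, the function $f(\cdot,w)$ is
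locally absolutely continuous and satisfies \eqref{eq:prof}. Proposition
\ref{prop:key} will show that $Q(f)$ is well defined for such $f$. Throughout,
\[
\varepsilon_0=\tfrac1{50}.
\]

\subsection{Previous results}

Let $P_{\le N}$ be the projection onto frequencies of size at most $N$. It was
shown in \cite{BSTW2024,BSTW2025} that
\begin{equation}\label{eq:stri}
\nm{e^{it\partial_x\partial_y}P_{\le N}u_0}_{L^4([0,1]\times\R\times\T)}
\lesssim N^{\frac14}\nm{u_0}_{L^2},
\end{equation}
and the power of $N$ is sharp; see also \cite{DFZ2025}. The obstruction is
visible in the exact solutions
\begin{equation}\label{eq:exact}
u(t,x,y)=\phi(x-nt)\,e^{-it|\phi(x-nt)|^2}e^{iny},\qquad n\in\Z,
\end{equation}
which do not disperse. Solutions of this type are used in \cite{ShW2026} to
prove norm inflation on the square torus. On that torus, unconditional
uniqueness for $s>\frac12$ was obtained by normal forms in \cite{BOW2025}. We
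will use neither \eqref{eq:stri} nor any existing local theory below $H^1$.

\subsection{Main results}

\begin{theorem}\label{thm:gwp}
Let $s>\frac12$, and let $u_0\in H^s(\R\times\T)$ satisfy
$\nm{u_0}_{L^2}\le\varepsilon_0$. Then \eqref{eq:nls} has a solution
$u\in C(\R;H^s)$ with $u(0)=u_0$, and the following hold.\\
(i) Any solution in $C(I;H^s)$ with the same data, on an interval $I\ni0$,
coincides with $u$.\\
(ii) The mass is conserved. With $\sigma=\min(s,2)$, we have for all $t$
\[
\nm{f(t)}_\infty\le2\nm{f_0}_\infty,\qquad
\nm{\jb{\partial_y}^\sigma u(t)}_{L^2}\le3\nm{\jb{\partial_y}^\sigma u_0}_{L^2}.
\]
(iii) For every $T$, the map $u_0\mapsto u\in C([-T,T];H^s)$ is Lipschitz on
$H^s$-bounded sets of such data.
\end{theorem}

\begin{remark}
Only the mass is required to be small; the $H^s$ norm is arbitrary. We make no
claim for large mass or for $s=\frac12$. Nor do we treat the square torus: our
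key estimate uses the fact that two rays with different speeds meet only once.
\end{remark}

In contrast with (ii), regularity in $x$ deteriorates for every solution. No
decay of the data is needed for this.

\begin{theorem}\label{thm:growth}
Let $u$ be as in Theorem \ref{thm:gwp}. Then
$\exp\big(i\int_0^t|f|^2d\tau\big)f(t)$ converges in $L^2(\Omega)$ as
$t\to\pm\infty$. If $u_0\neq0$, then
\begin{equation}\label{eq:lower}
\liminf_{t\to\pm\infty}\ |t|^{-s}\nm{u(t)}_{H^s}>0 .
\end{equation}
\end{theorem}

For localized data the asymptotics are explicit. Let
\[
\cB=\{\phi:\ \jb z^2\phi\in X,\ \nm\phi_2\le\varepsilon_0\}.
\]
Every $f_0\in\cB$ generates a unique global profile solution $f$, by
Proposition \ref{prop:glob} below.

\begin{theorem}\label{thm:scat}
(i) For each $f_0\in\cB$ there is a unique $\phi\in\cB$ such that
\begin{equation}\label{eq:scat}
\big\Vert f(t)-e^{-it|\phi|^2}\phi\big\Vert_2=O(t^{-1})\qquad
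\text{as }t\to+\infty .
\end{equation}
The map $f_0\mapsto\phi$ is a bijection of $\cB$ which preserves the $L^2$
norm.\\
(ii) If $u_0\in H^1$ is nonzero and $f_0\in\cB$, then
$\nm{u(t)}_{H^s}\simeq\jb t^s$ for $t\geq0$ and $0\le s\le1$, with constants
depending on $u_0$ and $s$.
\end{theorem}

In other words, the solution resolves into a sum of the waves \eqref{eq:exact},
one for each mode, and every such sum with $\phi\in\cB$ occurs exactly once.

\begin{remark}
Theorem \ref{thm:gwp} fails for $0<s<\frac12$, for the same reason as in
\cite{ShW2026}. Let $U$ be the solution \eqref{eq:exact} with $n=0$ and a small
nonzero $\phi\in C_c^\infty$. For $\mu\ge1$, the solution
$\delta\mu^{\frac12-s}U(\delta^2\mu^{1-2s}t,\mu x)$ has data of size
$O(\delta)$ in $H^s$. Its $\dot H^s$ norm at time $t>0$ is
$\delta\nm{U(\delta^2\mu^{1-2s}t)}_{\dot H^s}$, which tends to infinity with
$\mu$ by Theorem \ref{thm:scat}(ii).
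\end{remark}

\section{A Trilinear Estimate and Two Lemmas}\label{sec:prop}

For non-negative functions $g_1,g_2,g_3$ on $\Omega$, independent of time, let
\begin{equation}
K(g_1,g_2,g_3)(w)=\int_\R Q(g_1,g_2,g_3)(t,w)\,dt,\qquad K(g)=K(g,g,g).
\end{equation}

\begin{proposition}\label{prop:key}
For $1\le p\le\infty$,
\begin{equation}\label{eq:key}
\nm{K(g_1,g_2,g_3)}_p\le6\sum_{i=1}^3\nm{g_i}_p\prod_{l\ne i}\nm{g_l}_2 .
\end{equation}
Moreover, for $t>0$ and almost every $w=(n,z)$ with $|z|\le t/2$,
\begin{equation}\label{eq:tail}
\int_t^\infty Q(g)(\tau,w)\,d\tau\le
18\nm g_\infty\nm{g\mathbf 1_{\{|z|\ge t/2\}}}_2^2 .
\end{equation}
\end{proposition}

The proof is given in Appendix \ref{app:B}. It matters that \eqref{eq:key} is
\emph{linear} in the $L^\infty$ norm.

For non-negative $G$ and $D$, put
\[
Q_G(D)=Q(D,G,G)+Q(G,D,G)+Q(G,G,D),\qquad L_GD=\int_\R Q_G(D)\,dt .
\]
If $|f|,|\tilde f|\le G$, then $|Q(f)-Q(\tilde f)|\le Q_G(|f-\tilde f|)$. We
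call $G$ \emph{small} if $\nm G_2^2\le\frac1{300}$. In that case
\eqref{eq:key} gives
\begin{equation}\label{eq:L}
\nm{L_GD}_2\le\tfrac15\nm D_2,\qquad
\nm{L_GD}_\infty\le\tfrac15\nm D_\infty+3\nm G_\infty\nm D_2 .
\end{equation}
The maximum of two functions with $L^2$ norms at most $2\varepsilon_0$ is
small.

\begin{lemma}\label{lem:maj}
Let $g_0\in X$ be non-negative, with $\nm{g_0}_2\le\varepsilon_0$. There is a
non-negative function $g$, called the \emph{majorant} of $g_0$, such that
\begin{equation}
g=g_0+K(g),\qquad \nm g_p\le2\nm{g_0}_p\quad(p=2,\infty).
\end{equation}
If $W=\jb n^\sigma$ or $W=\jb z^\sigma$, with $0\le\sigma\le2$, then
$\nm{Wg}_2\le3\nm{Wg_0}_2$. If $Wg_0\in X$, then $Wg\in X$.
\end{lemma}

\begin{proof}
Define $g_{k+1}=g_0+K(g_k)$. This sequence is increasing. If
$\nm{g_k}_p\le2\nm{g_0}_p$ for $p=2,\infty$, then \eqref{eq:key} gives
\[
\nm{g_{k+1}}_p\le\nm{g_0}_p+18(2\varepsilon_0)^2\cdot2\nm{g_0}_p
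\le2\nm{g_0}_p .
\]
We obtain $g$ by monotone convergence.

The arguments $w_1,w_2,w_3$ in each term of $Q$ satisfy $w=w_1-w_2+w_3$. Hence
$W(w)\le3\sum_iW(w_i)$, and
\[
Wg_{k+1}\le Wg_0+3L_g(Wg_k).
\]
By \eqref{eq:L} and induction, $\nm{Wg_k}_2\le\frac52\nm{Wg_0}_2$, and then
\[
\nm{Wg_k}_\infty\le\tfrac52\big(\nm{Wg_0}_\infty+9\nm g_\infty\nm{Wg}_2\big).
\]
We conclude by letting $k\to\infty$.
\end{proof}

\begin{lemma}\label{lem:lin}
Let $G$ be small, let $A>0$ satisfy $\nm G_\infty\le A$, and put
$\lambda=12A^2$. Let $d\ge0$ be continuous in $t\in J$ for almost every $w$,
with $d^*_J\in L^2$. Suppose that, for some $t_0\in J$ and $r=r(w)\geq0$,
\begin{equation}\label{eq:linhyp}
d(t)\le r+\Big|\int_{t_0}^t\big(3G^2d+Q_G(d)\big)\,d\tau\Big|,\qquad t\in J .
\end{equation}
Then $D=\sup_{t\in J}e^{-\lambda|t-t_0|}d(t)$ satisfies $\nm D_2\le2\nm r_2$.
If $d$ is bounded, then also $\nm D_\infty\le2\nm r_\infty+12A\nm r_2$.
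\end{lemma}

\begin{proof}
From \eqref{eq:linhyp} we get $D\le r+\frac14D+L_GD$. Now apply the two
estimates in \eqref{eq:L}, in that order.
\end{proof}

We will repeatedly use an elementary fact about ordinary differential
equations. If $V$ is real and locally integrable, then
\begin{equation}\label{eq:ode}
ih'=Vh+R\quad\Longrightarrow\quad
|h(t)|\le|h(t_0)|+\Big|\int_{t_0}^t|R|\,d\tau\Big| .
\end{equation}

\section{Global Solutions of the Profile Equation}\label{sec:glob}

\begin{proposition}\label{prop:glob}
Let $t_0\in\R$, and let $\phi\in X$ satisfy $\nm\phi_2\le\varepsilon_0$. Let
$g$ be the majorant of $|\phi|$.\\
(i) There is a profile solution $f$ on $\R$ with $f(t_0)=\phi$ and
$|f(t)|\le g$ for all $t$.\\
(ii) Any profile solution on an interval containing $t_0$, with the same data,
coincides with $f$.\\
(iii) We have $\nm{f(t)}_2=\nm\phi_2$ for all $t$.\\
(iv) If $\tilde f$ is the solution with data $\tilde\phi$ satisfying the same
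hypotheses, and $J\ni t_0$ is compact, then
\begin{equation}\label{eq:lip}
\big\Vert(f-\tilde f)^*_J\big\Vert_2\le C\Vert\phi-\tilde\phi\Vert_2,\qquad
\big\Vert(f-\tilde f)^*_J\big\Vert_X\le C\Vert\phi-\tilde\phi\Vert_X,
\end{equation}
where $C$ depends only on $|J|$ and a bound for
$\nm\phi_\infty+\Vert\tilde\phi\Vert_\infty$.
\end{proposition}

\begin{proof}
(i) Let $A=1+\nm g_\infty$ and $\lambda=12A^2$. Consider the measurable
functions $f$ on $\R\times\Omega$ which, for almost every $w$, are continuous
in $t$ and satisfy $|f|\le g$. They form a complete metric space for the
distance
\[
\Big\Vert\sup_te^{-\lambda|t-t_0|}|f(t)-\tilde f(t)|\Big\Vert_2 .
\]
Given $f$, define $h$ by solving, for each $w$, the linear equation
\[
i\partial_th=|f|^2h+Q(f),\qquad h(t_0)=\phi .
\]
By \eqref{eq:ode}, $|h|\le|\phi|+K(g)=g$, so $h$ belongs to the same space. If
$\tilde h$ corresponds to $\tilde f$, then
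\[
i\partial_t(h-\tilde h)=|f|^2(h-\tilde h)+(|f|^2-|\tilde f|^2)\tilde h
+Q(f)-Q(\tilde f).
\]
Consequently
\[
|h-\tilde h|(t)\le\Big|\int_{t_0}^t\big(2g^2|f-\tilde f|
+Q_g(|f-\tilde f|)\big)\,d\tau\Big| .
\]
By \eqref{eq:L}, the map $f\mapsto h$ is a contraction with constant
$\frac16+\frac15$. Its fixed point is the required solution.

(iv) Let $G$ be the maximum of the two majorants. It is small, and
$d=|f-\tilde f|$ satisfies \eqref{eq:linhyp} with $r=|\phi-\tilde\phi|$. Lemma
\ref{lem:lin} gives \eqref{eq:lip}.

(ii) Let $\tilde f$ be another profile solution with data $\phi$, and let $F_t$
be the supremum of $|\tilde f|$ over the times between $t_0$ and $t$. By
\eqref{eq:ode}, $F_t\le|\phi|+K(F_t)$, and so
\[
\nm{F_t}_2\le\varepsilon_0+18\nm{F_t}_2^3 .
\]
The function $t\mapsto\nm{F_t}_2$ is continuous by dominated convergence. It
starts at a value not exceeding $\varepsilon_0$ and cannot take the value
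$2\varepsilon_0$. Hence $G=\max(F_t,g)$ is small. Since
$G\le|\phi|+K(G)$, we have
\[
0\le G-g\le K(G)-K(g)\le L_G(G-g).
\]
By \eqref{eq:L}, $G=g$, which means that $|\tilde f|\le g$. Lemma
\ref{lem:lin}, with $r=0$, now gives $\tilde f=f$.

(iii) We have
\begin{equation}\label{eq:dens}
\partial_t|f|^2=2\operatorname{Im}\big(\bar fQ(f)\big).
\end{equation}
Since $\int gK(g)\,dw<\infty$, we may integrate this term by term. Let
$I_{a,b}(t)$ be the contribution of the pair $(a,b)$ to $\int\bar fQ(f)\,dw$.
The translation $w\mapsto w-av_t$ shows that $\overline{I_{a,b}}=I_{-a,b}$.
Therefore $\int\bar fQ(f)\,dw$ is real for almost every $t$.
\end{proof}

\section{Persistence of Regularity}\label{sec:pers}

Write $\phi^h(n,z)=\phi(n,z+h)$ and $\delta_h\phi=\phi^h-\phi$. For
$0<s\le1$ we have $\nm\phi_{\cH^s}\simeq\nm{\jb n^s\phi}_2+[\phi]_s$, where
\[
[\phi]_s^2=\int_\R\frac{\nm{\delta_h\phi}_2^2}{|h|^{1+2s}}\,dh\quad(s<1),
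\qquad
[\phi]_1=\sup_{h\ne0}\frac{\nm{\delta_h\phi}_2}{|h|}.
\]

\begin{proposition}\label{prop:pers}
Let $s$ and $u_0$ be as in Theorem \ref{thm:gwp}. Let $f$ be the profile
solution with data $f_0$, and let $u$ be the function with profile $f$. Then
$u$ solves \eqref{eq:nls}, satisfies part (ii) of Theorem \ref{thm:gwp}, and
obeys
\[
\sup_{|t|\le T}\nm{u(t)}_{H^s}\le C\big(s,T,\nm{u_0}_{H^s}\big).
\]
If $s>1$, then $u\in C(\R;H^s)$.
\end{proposition}

\begin{proof}
Part (ii) of Theorem \ref{thm:gwp} follows from Lemma \ref{lem:maj} and
Proposition \ref{prop:glob}. By dominated convergence, $u\in C(\R;L^2)$.

Equation \eqref{eq:prof} is invariant under translations in $z$. We may
therefore apply \eqref{eq:lip} to $f$ and $f^h$, which gives
\begin{equation}\label{eq:diff}
\big\Vert(\delta_hf)^*_{[-T,T]}\big\Vert_2\le C\nm{\delta_hf_0}_2 .
\end{equation}
Thus $u$ is bounded in $H^{\min(s,1)}$ on $[-T,T]$. In particular it solves
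\eqref{eq:nls}, and the proof is complete when $s\le1$.

Suppose that $s>1$, so that $\sigma=\min(s,2)>1$. The inequality
$\nm\psi_{L^\infty(\R)}^2\le\nm\psi_{L^2}\nm{\psi'}_{L^2}$, followed by
H\"older's inequality in $n$, yields
\[
\nm{u(t)}_{L^\infty}\le\sum_n\nm{f(t,n,\cdot)}_{L^\infty}
\le\Big(\sum_n\jb n^{-\sigma}\Big)^{\frac12}
\nm{\jb n^\sigma f(t)}_2^{\frac12}\nm{\partial_zf(t)}_2^{\frac12}.
\]
Hence $u$ is bounded on $[-T,T]\times\R\times\T$. Since $H^s$ is an algebra,
Duhamel's formula has a maximal solution $\tilde u$, continuous in $H^s$, with
data $u_0$. Gronwall's inequality in $L^2$ shows that $\tilde u=u$ for as long
as $\tilde u$ exists. The standard estimate
\[
\nm{|u|^2u}_{H^s}\lesssim\nm u_{L^\infty}^2\nm u_{H^s}
\]
and Gronwall's inequality then give the stated bound, so $\tilde u$ is global.
\end{proof}

\section{Continuity of the Solution Map}\label{sec:cont}

\begin{proposition}\label{prop:cont}
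Let $u,\tilde u$ be two solutions given by Proposition \ref{prop:pers}, whose
data have $H^s$ norms at most $M$. Then
\[
\sup_{|t|\le T}\nm{u(t)-\tilde u(t)}_{H^s}\le
C(s,T,M)\nm{u_0-\tilde u_0}_{H^s}.
\]
\end{proposition}

\begin{proof}
For $s>1$, this follows from Proposition \ref{prop:pers}, the algebra property,
and Gronwall's inequality. Let $\frac12<s\le1$. Put $d=f-\tilde f$ and
$\eta=\nm{d(0)}_{\cH^s}$, and let $G$ be the maximum of the two majorants. All
suprema in time are taken over $[-T,T]$. By \eqref{eq:lip},
$\nm{d^*}_X\le C\eta$.

The weight $W=\jb n^s$ satisfies $W(w_1-w_2+w_3)\le\sum_iW(w_i)$, and
$\nm{WG}_2\le C$ by Lemma \ref{lem:maj}. Hence $W|d|$ satisfies
\eqref{eq:linhyp}, where $r$ is the sum of $W|d(0)|$ and of the six terms
obtained by applying $K$ to $d^*$, $WG$ and $G$ in some order. By
\eqref{eq:key}, $\nm r_2\le C\eta$. Lemma \ref{lem:lin} gives
$\nm{Wd^*}_2\le C\eta$.

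Next, let $N(f_1,f_2,f_3)=f_1\bar f_2f_3+Q(f_1,f_2,f_3)$, so that
\[
i\partial_td=N(d,f,f)+N(\tilde f,d,f)+N(\tilde f,\tilde f,d).
\]
We apply $\delta_h$, using the rule $\delta_h(pq)=(\delta_hp)q+p^h\delta_hq$
with the factor $d$ in the role of $p$. The three terms in which $\delta_h$
falls on $d$ are bounded together by $3G^2|\delta_hd|+Q_G(|\delta_hd|)$. Each
of the six other terms has one factor $d^h$, one factor $\delta_hf$ or
$\delta_h\tilde f$, and one factor bounded by $G$ or $G^h$. By \eqref{eq:key}
and \eqref{eq:diff}, the time integral of its modulus has $L^2$ norm at most
\[
C\nm{d^*}_X\big(\nm{\delta_hf_0}_2+\Vert\delta_h\tilde f_0\Vert_2\big).
\]
Another application of Lemma \ref{lem:lin} gives
\[
\nm{(\delta_hd)^*}_2\le C\nm{\delta_hd(0)}_2
+C\eta\big(\nm{\delta_hf_0}_2+\Vert\delta_h\tilde f_0\Vert_2\big).
\]
It follows that $[d(t)]_s\le C\eta$ for $|t|\le T$.
\end{proof}

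\begin{proof}[Proof of Theorem \ref{thm:gwp}]
It remains to prove continuity in time when $s\le1$, and uniqueness. The data
$P_{\le N}u_0$ lie in $H^2$, have no larger mass, and converge to $u_0$ in
$H^s$. The corresponding solutions belong to $C(\R;H^2)$. By Proposition
\ref{prop:cont} they converge to $u$ in $H^s$, locally uniformly in time, so
$u\in C(\R;H^s)$. Uniqueness follows from Proposition \ref{prop:glob}(ii) and
Proposition \ref{prop:unc}.
\end{proof}

\section{Growth of Sobolev Norms}\label{sec:growth}

The idea is that the argument of $f$ winds a number of times proportional to
$t$ over a fixed interval on which $|f|$ is bounded from below.

\begin{proof}[Proof of Theorem \ref{thm:growth}]
By the symmetry $u\mapsto\bar u(-t,x,y)$, it is enough to consider
$t\to+\infty$. Since $s>\frac12$, we may take $f$ to be jointly continuous in
$(t,z)$. Let $g$ be the majorant of $|f_0|$, and put
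\[
\Theta(t,w)=\int_0^t|f(\tau,w)|^2\,d\tau,\qquad\psi=e^{i\Theta}f .
\]
For almost every $w$ we have $|\partial_t\psi|\le Q(g)$. By \eqref{eq:tail} and
continuity,
\[
|\psi(t',n,z)-\psi(t,n,z)|\le18\nm g_\infty
\nm{g\mathbf 1_{\{|z|\ge t/2\}}}_2^2,\qquad t'\ge t\ge2|z| .
\]
Therefore $\psi(t)$ converges, locally uniformly in $z$, to a continuous
function $\psi_+$. As $|\psi|\le g$, the convergence also holds in
$L^2(\Omega)$. In particular $\nm{\psi_+}_2=\nm{f_0}_2$. We also have
$\Theta(t,w)/t\to|\psi_+(w)|^2$ for every $w$.

Assume that $u_0\ne0$. Fix $n$ such that $\psi_+(n,\cdot)$ does not vanish
identically, and omit $n$ from the notation. Since $\psi_+$ is continuous and
square integrable, $|\psi_+|$ is not constant on any component of
$\{\psi_+\ne0\}$. So there are an interval $[z_-,z_+]$ and $\kappa>0$ with
\[
|\psi_+|\ge2\kappa\ \text{ on }[z_-,z_+],\qquad
|\psi_+(z_-)|\ne|\psi_+(z_+)| .
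\]
For large $t$, we have $|\psi(t)-\psi_+|<\kappa$ on this interval. Then
$|f(t)|\ge\kappa$ there, and $\psi(t)/\psi_+$ has positive real part. Thus
$f(t,\cdot)$ has a continuous argument $\vartheta$ on $[z_-,z_+]$, with
\[
\vartheta(z_+)-\vartheta(z_-)=\Theta(t,z_-)-\Theta(t,z_+)+O(1).
\]
The right side has modulus at least $ct$ for large $t$, with $c>0$. Hence there
are points $\zeta_0<\dots<\zeta_m$ in $[z_-,z_+]$, with $m\gtrsim t$, such that
$|\vartheta(\zeta_j)-\vartheta(\zeta_{j-1})|=\pi$. At these points
\[
|f(t,\zeta_j)-f(t,\zeta_{j-1})|\ge2\kappa .
\]

Suppose first that $s<1$. The embedding $H^s(0,1)\subset C[0,1]$, applied
modulo constants and rescaled to $I_j=[\zeta_{j-1},\zeta_j]$, gives
\[
\kappa^2\lesssim|I_j|^{2s-1}\iint_{I_j\times I_j}
\frac{|f(t,z)-f(t,z')|^2}{|z-z'|^{1+2s}}\,dz\,dz' .
\]
Summing over $j$ and using Jensen's inequality, we find
\[
[f(t)]_s^2\gtrsim\kappa^2\sum_{j=1}^m|I_j|^{1-2s}
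\ge\kappa^2(z_+-z_-)^{1-2s}m^{2s}.
\]
This proves \eqref{eq:lower}. For $s\ge1$, we use the case just proven and
conservation of mass:
\[
t^{\frac34}\lesssim\nm{u(t)}_{H^{3/4}}\le
\nm{u_0}_{L^2}^{1-\frac3{4s}}\nm{u(t)}_{H^s}^{\frac3{4s}}.\qedhere
\]
\end{proof}

\section{Asymptotic Completeness}\label{sec:scat}

Each term of $\bar fQ(f)$ involves four points $w+cv_t$, with
$c\in\{0,a,a+b,b\}$. The differences of any three of these values of $c$
include $\pm a$ and $\pm b$. Since $(a,b)\ne0$, among any three of the four
points there is one with $|z|\ge|t|/2$. Writing $H=\jb z^2G$, we deduce that
\begin{equation}\label{eq:decay}
Q(G)\le4t^{-2}Q(H),\qquad G\,Q_G(D)\le4t^{-2}H\,Q_H(D).
\end{equation}
This decay allows us to replace the exponential bounds of Lemma \ref{lem:lin}
by polynomial ones.

\begin{lemma}\label{lem:stab}
Let $f,\tilde f$ be global profile solutions bounded by a small function $G$
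with $\Vert\jb z^2G\Vert_X\le M$. Put $d=f-\tilde f$,
$\rho=|f|^2-|\tilde f|^2$ and $T_0=\max(1,2000M^4)$. For all $T\ge T_0$,
\begin{align}
\nm{d(T_0)}_2&\le2\nm{d(T)}_2+2MT\nm{\rho(T)}_2,\label{eq:back}\\
\nm{d(T)}_2&\le2(1+2M^2)\,T\nm{d(T_0)}_2 .\label{eq:forw}
\end{align}
\end{lemma}

\begin{proof}
The difference solves
\[
i\partial_td=|f|^2d+\rho\tilde f+Q(f)-Q(\tilde f).
\]
We will apply \eqref{eq:ode} to this equation; the source is bounded by
$G|\rho|+Q_G(|d|)$. By \eqref{eq:dens} and \eqref{eq:decay},
\[
|\partial_t\rho|\le8t^{-2}\big(|d|\,Q(H)+H\,Q_H(|d|)\big).
\]
Let $E(D)=DK(H)+HL_HD$. By \eqref{eq:key}, $\nm{E(D)}_2\le72M^3\nm D_2$. The
choice of $T_0$ and \eqref{eq:L} then give
\begin{equation}\label{eq:absorb}
\nm{8T_0^{-1}G\,E(D)+L_GD}_2\le\tfrac12\nm D_2 .
\end{equation}

First let $D=d^*_{[T_0,T]}$. For $T_0\le t\le T$ we have
$|\rho(t)|\le|\rho(T)|+8t^{-2}E(D)$. Integrating backwards from $T$, we get
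\[
D\le|d(T)|+TG|\rho(T)|+8T_0^{-1}G\,E(D)+L_GD .
\]
Together with \eqref{eq:absorb}, this proves \eqref{eq:back}.

Now let $D=\sup_{T_0\le t\le T}t^{-1}|d(t)|$. Then
$|\rho(t)|\le2G|d(T_0)|+8T_0^{-1}E(D)$. Integrating forwards from $T_0$ and
dividing by $t$, we get
\[
D\le(1+2G^2)|d(T_0)|+8T_0^{-1}G\,E(D)+L_GD .
\]
This proves \eqref{eq:forw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scat}]
(i) Let $f_0\in\cB$, and let $g$ be the majorant of $|f_0|$. By Lemma
\ref{lem:maj} and \eqref{eq:key}, the function $k=K(\jb z^2g)$ belongs to $X$.
By \eqref{eq:dens} and \eqref{eq:decay}, $|f(t)|^2$ converges almost everywhere
to a limit $\varrho$, with error at most $8t^{-2}gk$. Therefore
\[
|\partial_t(e^{it\varrho}f)|\le8t^{-2}g^2k+Q(g),
\]
which is integrable on $[1,\infty)$. So $e^{it\varrho}f$ has a limit $\phi$,
with $|\phi|^2=\varrho$. For $t\ge1$ we obtain
\begin{equation}\label{eq:rates}
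\big||f(t)|^2-|\phi|^2\big|\le8t^{-2}gk,\qquad
\big|f(t)-e^{-it|\phi|^2}\phi\big|\le8t^{-1}g^2k+4t^{-2}k .
\end{equation}
This implies \eqref{eq:scat}. Moreover $|\phi|\le g$ and
$\nm\phi_2=\nm{f_0}_2$, so $\phi\in\cB$. The function $\phi$ is unique, since
\eqref{eq:scat} determines first $|\phi|$ and then $\phi$.

Suppose that two solutions have the same $\phi$. By \eqref{eq:rates}, the right
side of \eqref{eq:back} is $O(T^{-1})$. The solutions therefore agree at time
$T_0$, and hence at all times. This proves injectivity.

To prove surjectivity, fix $\phi\in\cB$. Now let $g$ be the majorant of
$|\phi|$, and define $k$ as before. For $T\ge1$, let $f^T$ be the global profile
solution with
\[
f^T(T)=e^{-iT|\phi|^2}\phi .
\]
All these solutions are bounded by the same function $g$. Integrating from $T$
instead of from infinity, we see that $f^T$ satisfies \eqref{eq:rates} for
$1\le t\le T$. For $T'>T\ge T_0$, we apply \eqref{eq:back} to $f^{T'}$ and
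$f^T$, and obtain
\[
\Vert f^{T'}(T_0)-f^T(T_0)\Vert_2\le CT^{-1}.
\]
By \eqref{eq:lip}, $f^T(0)$ converges in $L^2$ as $T\to\infty$. Its limit $f_0$
satisfies $|f_0|\le g$ and $\nm{f_0}_2=\nm\phi_2$, so $f_0\in\cB$. By
\eqref{eq:lip} again, $f^T(t)$ converges in $L^2$, for every $t$, to the
solution with data $f_0$. That solution inherits \eqref{eq:rates}, and so it
satisfies \eqref{eq:scat}.

(ii) For $|h|\le1$, apply \eqref{eq:forw} to $f$ and $f^h$, with
$G=\max(g,g^h)$, where $g$ is the majorant of $|f_0|$. The constant $M$ can be
chosen independent of $h$. Using \eqref{eq:diff} on $[0,T_0]$, we get
\[
\nm{\delta_hf(t)}_2\le C\jb t\nm{\delta_hf_0}_2,\qquad t\ge0 .
\]
Letting $h\to0$ and recalling Theorem \ref{thm:gwp}(ii), we find
$\nm{u(t)}_{H^1}\lesssim\jb t$. Interpolation with the mass gives the upper
bound for $0\le s\le1$. The lower bound for $s>\frac12$ is \eqref{eq:lower}.
For $s\le\frac12$, define $\theta$ by $\theta s+1-\theta=\frac34$. Then
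\[
\jb t^{\frac34}\lesssim\nm{u(t)}_{H^{3/4}}\le
\nm{u(t)}_{H^s}^\theta\nm{u(t)}_{H^1}^{1-\theta}
\lesssim\nm{u(t)}_{H^s}^\theta\jb t^{1-\theta},
\]
which gives $\nm{u(t)}_{H^s}\gtrsim\jb t^s$.
\end{proof}

\appendix

\section{An Estimate for Arbitrary $H^s$ Solutions}\label{app:A}

Proposition \ref{prop:glob} gives uniqueness only when the supremum of $|f|$
along characteristics is square integrable. We show here that this condition
is automatic. No smallness is assumed.

\begin{proposition}\label{prop:unc}
Let $s>\frac12$, and let $u\in C(I;H^s)$ solve \eqref{eq:nls} in the sense of
distributions. Then the profile of $u$ has a representative which is a profile
solution on $I$.
\end{proposition}

\begin{proof}
We may assume that $I$ is compact. Constants will depend on $s$, $|I|$ and
$\nm u_{L^\infty H^s}$. The one-dimensional Sobolev embeddings in $y$ and in
$x$ give
\[
\nm{(|u|^2u)_n}_{L^2_x}\le\nm u_{L^6_xL^3_y}^3\lesssim\nm u_{H^{1/2}}^3 .
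\]
Thus $\partial_tf(\cdot,n,\cdot)$ is bounded in $L^\infty_tL^2_z$, uniformly in
$n$. We can therefore choose $f$ absolutely continuous in $t$ for almost every
$w$. Let $J=[t_0,t_1]\subset I$ and $F=f^*_J$. For dyadic $N\ge1$,
\begin{equation}\label{eq:crude}
m(N):=\nm{F\mathbf 1_{\{|n|\le N\}}}_2\le CN^{\frac12}.
\end{equation}
It suffices to show that $m$ is bounded when $|J|$ is small enough.

Let $V=|u|^2$, with Fourier coefficients $V_a(t,x)$, and let
$\delta=s-\frac12$. Since $H^{1/2}\subset L^4$, we have for $M\ge1$
\begin{equation}\label{eq:V}
\sum_a\nm{V_a}^2_{L^2(J\times\R)}\le C|J|,\qquad
\sum_{|a|>M/2}\nm{V_a}_{L^2(J\times\R)}^2\le C|J|M^{-2\delta}.
\end{equation}
For the second bound, let $P$ project onto the modes $|n|\le M/4$. Then
$|Pu|^2$ does not contribute to the sum, while
$\nm{u-Pu}_{L^4}\le CM^{-\delta}$.

We have $(|u|^2u)_n=\sum_aV_{-a}u_{n+a}$, and $V_0$ is real. By \eqref{eq:ode},
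\[
F(w)\le|f(t_0,w)|+\sum_{a\ne0}\int_J|V_{-a}(t,z+nt)|\,F(w+av_t)\,dt .
\]
Integrate this against $h\ge0$, supported in $|n|\le N$, with $\nm h_2=1$. The
last term becomes
\[
\sum_{a\ne0}\int_J\int_\R|V_{-a}|\,B_a[F]\,dx\,dt,
\]
where
\[
B_a[\Phi](t,x)=\sum_nh(n,x-nt)\,\Phi\big(n+a,x-(n+a)t\big).
\]
We split $F$ into its restrictions to $|n|\le4N$ and to $M<|n|\le2M$, for
dyadic $M\ge4N$.

For the first piece $\Phi$, we expand the square and use \eqref{eq:key}:
\[
\sum_{a\ne0}\nm{B_a[\Phi]}_{L^2_{t,x}}^2\le\int_\Omega h\,K(\Phi,\Phi,h)\,dw
\le18\,m(4N)^2 .
\]
For a piece $\Phi$ supported in $M<|n|\le2M$, only $|a|>M/2$ contributes. The
Cauchy--Schwarz inequality in $n$, followed by a change of variables in
$(t,x)$, gives
\[
\sum_a\nm{B_a[\Phi]}_{L^2_{t,x}}^2\le(2N+1)\sum_{n}\sum_{|a|>M/2}
\frac{\nm{h(n,\cdot)}_{L^2}^2\nm{\Phi(n+a,\cdot)}_{L^2}^2}{|a|}
\le\frac{6N}M\,m(2M)^2 .
\]

Define $\mu(N)=\sup_{N'\ge N}(N/N')^{1/2}m(N')$, the supremum being over dyadic
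$N'$. It is finite by \eqref{eq:crude}. Combining the last two estimates with
\eqref{eq:V}, and summing $M^{-\delta}$ over dyadic $M$, we get
\[
m(N)\le\nm{f(t_0)}_2+C|J|^{\frac12}\mu(N).
\]
Since $(N/N')^{1/2}\mu(N')\le\mu(N)$ for $N'\ge N$, the same inequality holds
with $\mu(N)$ on the left. If $C|J|^{1/2}\le\frac12$, it follows that
$m(N)\le\mu(N)\le2\nm{f(t_0)}_2$ for all $N$.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{app:B}

Call a pair of integers $(c,c')$ \emph{balanced} if both are nonzero and
$\frac12\le|c/c'|\le2$. We first show that, for all non-negative $h,h'$ and all
$w=(n,z)$,
\begin{equation}\label{eq:bil}
\sum_{(c,c')\text{ balanced}}\int_\R h(w+cv_t)\,h'(w+c'v_t)\,dt
\le6\nm h_2\nm{h'}_2 .
\end{equation}
By the Cauchy--Schwarz inequality in $t$, the integral is at most
\[
|cc'|^{-\frac12}\nm{h(n+c,\cdot)}_{L^2}\nm{h'(n+c',\cdot)}_{L^2}.
\]
The kernel $|cc'|^{-1/2}$, restricted to balanced pairs, is symmetric. Its row
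sums are bounded by
\[
2|c|^{-\frac12}\sum_{j=1}^{2|c|}j^{-\frac12}\le4\sqrt2<6 .
\]
So \eqref{eq:bil} follows from Schur's test.

Now put $c_1=a$, $c_2=a+b$, $c_3=b$, so that $g_i$ is evaluated at $w+c_iv_t$.
Partition $\Z^2\setminus\{0\}$ into
\[
\Gamma_1=\{|a|<\tfrac12|b|\},\qquad
\Gamma_2=\{(a,b)\text{ balanced}\},\qquad
\Gamma_3=\{|b|<\tfrac12|a|\},
\]
and write $K=K_1+K_2+K_3$ accordingly. For each $i$, let $l<m$ be the two
indices different from $i$. The speeds of $g_l$ and $g_m$, relative to the
output and relative to $g_i$, are as follows:
\[
\begin{array}{c|c|c}
i&(c_l,\ c_m)&(c_l-c_i,\ c_m-c_i)\\ \hline
1&(a+b,\ b)&(b,\ b-a)\\
2&(a,\ b)&(-b,\ -a)\\
3&(a,\ a+b)&(a-b,\ a)
\end{array}
\]
For $(a,b)\in\Gamma_i$, both pairs in row $i$ are balanced, and each of them
determines $(a,b)$.

Bound $g_i$ by its supremum and apply \eqref{eq:bil} to the first pair. This
gives
\[
\nm{K_i}_\infty\le6\nm{g_i}_\infty\nm{g_l}_2\nm{g_m}_2 .
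\]
Next, integrate $K_i$ over $\Omega$. For fixed $t,a,b$, change variables to
$w'=w+c_iv_t$, and then apply \eqref{eq:bil} at the point $w'$ to the second
pair. This gives
\[
\nm{K_i}_1\le6\nm{g_i}_1\nm{g_l}_2\nm{g_m}_2 .
\]
Since $K_i$ is linear in $g_i$, interpolation yields the same bound in every
$L^p$. Summing over $i$ proves \eqref{eq:key}.

Finally, if $\tau\ge t\ge2|z|$ and $c\ne0$, then $|z-c\tau|\ge t/2$. When the
time integral is restricted to $[t,\infty)$, we may therefore replace $g_l$ and
$g_m$ in the $L^\infty$ estimate by their restrictions to $\{|z|\ge t/2\}$.
This proves \eqref{eq:tail}.\qed

\end{document}
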